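\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\bv}{\mathbf v}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The Modified K\"ahler-Ricci Flow in the Big Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract: We continue Zhang's modified K\"ahler-Ricci flow through all of its non-collapsed singularities, on any closed K\"ahler manifold, and prove that it stays smooth on the ample locus. The flow converges for every big limiting class, and we find the optimal exponential rate. An example shows that convergence can fail for a pseudoeffective limiting class.

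\section{Set-up and Motivation}

Cao \cite{cao} showed that the K\"ahler-Ricci flow produces Yau's solution \cite{yau} of the complex Monge-Amp\`ere equation in a K\"ahler class. In order to reach classes which are not K\"ahler, Zhang \cite{zhang} added a term which moves the class along a segment. That segment may leave the K\"ahler cone in finite time, and then the classical flow stops short of its target. The purpose of this paper is to follow it to the end.

Let $(X,\omega_0)$ be a closed connected K\"ahler manifold of dimension $n$. Fix a smooth volume form $\Omega=e^h\omega_0^n$ and a smooth closed real $(1,1)$-form $\omega_\infty$. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and use a dot for $\partial/\partial t$. With $\omega_t=\omega_\infty+e^{-t}(\omega_0-\omega_\infty)$, Zhang's flow is
\begin{equation}\label{flow}
\dot u=\log\frac{(\omega_t+dd^cu)^n}{\Omega},\qquad u(0,\cdot)=0 .
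\end{equation}
The metrics $\tilde\omega_t=\omega_t+dd^cu_t$, where $u_t=u(t,\cdot)$, satisfy
$$\frac{\partial\tilde\omega_t}{\partial t}=-\Ric(\tilde\omega_t)+\Ric(\Omega)-e^{-t}(\omega_0-\omega_\infty).$$

A class $[\theta]$ is \emph{pseudoeffective} if it contains a closed positive current, and \emph{big} if it contains a K\"ahler current. Its ample locus $\Amp[\theta]$ consists of the points near which some K\"ahler current in $[\theta]$ with analytic singularities is smooth. Let $V_\theta$ be the largest nonpositive $\theta$-plurisubharmonic ($\theta$-psh) function. A $\theta$-psh function has \emph{minimal singularities} if it differs from $V_\theta$ by a bounded function. We set
$$T=\sup\{t:[\omega_t]\text{ is big}\},\qquad V_t=V_{\omega_t},\qquad U_t=\Amp[\omega_t],$$
$$\cU=\{(x,t):0\le t<T,\ x\in U_t\}.$$

\begin{rema}
Zhang \cite{zhang} proved existence while $[\omega_t]$ is K\"ahler, and exponential convergence when $[\omega_\infty]$ is K\"ahler. For $X$ projective and $[\omega_\infty]$ big, he obtained local convergence at a finite singular time whose class is semi-ample. He conjectured convergence at infinity for $[\omega_\infty]$ semi-ample and big, and Yuan \cite{yuan} proved this. Wu and Zhang \cite{wz} studied the singularities further. These works end at the boundary of the K\"ahler cone, and we know of no earlier rate of convergence for a degenerate limiting class.

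For the usual K\"ahler-Ricci flow, the singular set at the first singular time was identified by Collins and Tosatti \cite{ct}. Song and Tian \cite{st} continue the flow on projective varieties through divisorial contractions and flips. Viscosity and pluripotential flows in big classes were constructed by T\^o \cite{to} and Dang \cite{dang}, with potentials that are continuous on a Zariski open set. The stationary equation in a big class was solved in \cite{begz}. Smoothness of its solution on the ample locus was proved there for nef classes, and very recently for all big classes by Guyett and Mc Gowan \cite{gm}.
\end{rema}

Here is the result.

\begin{theo}\label{main}
The flow \eqref{flow} can be continued for as long as $[\omega_t]$ is big, in the following sense.

1) There is a unique family of $\omega_t$-psh functions $u_t$, $0\le t<T$, such that $u_t-V_t$ is bounded, locally uniformly in $t$, and such that on $\cU$ the function $u$ is smooth, has $\tilde\omega_t>0$ and solves \eqref{flow}. The set $\cU$ is the largest open subset of $X\times[0,T)$ on which $u$ is locally bounded. If $T<\infty$, then $u_t$ converges in $L^1$, as $t\to T$, to an $\omega_T$-psh function with minimal singularities. All of this also holds for $\omega_t=\omega_0-t\Ric(\Omega)$, that is, for the usual K\"ahler-Ricci flow.

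2) Let $[\omega_\infty]$ be big, and normalize $\int_X\Omega=\vol[\omega_\infty]$. Then $u_t$ converges to an $\omega_\infty$-psh function $\varphi$ with minimal singularities, and $\hat\omega=\omega_\infty+dd^c\varphi$ is a smooth K\"ahler metric on $U_\infty$ with $\hat\omega^n=\Omega$. The Laplacian $\operatorname{tr}_{\hat\omega}dd^c$ (Friedrichs extension) has a spectral gap $\Lambda>0$. For every compact $K\subset U_\infty$ and every $k$,
$$\|u_t-\varphi\|_{L^1(X)}+\|u_t-\varphi\|_{C^k(K)}\le C_{K,k}\,r(t),\qquad
r(t)=\begin{cases}e^{-\min(1,\Lambda)t},&\Lambda\ne1,\\ (1+t)e^{-t},&\Lambda=1.\end{cases}$$
For each value of $\Lambda>0$ there are examples in which this rate is attained.

3) There is a projective manifold, with data for which $[\omega_\infty]$ is pseudoeffective, such that $T=\infty$ and $\tilde\omega_t$ has no limit as $t\to\infty$, even in the sense of currents.
\end{theo}

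Parts 1) and 2) assume neither projectivity, nefness nor semi-ampleness. The normalization in 2) only changes $u$ by a multiple of $t$. Part 3) shows that convergence does not extend to the closure of the big cone. We do not decide whether it holds for all nef classes of volume zero.

The proof replaces $\log\det$ by a concave operator defined on all Hermitian matrices, so that the approximate flows never become singular. Approximations of this kind come from the theory of Bellman equations; see \cite{dps} for a recent use in K\"ahler geometry. The main point is that the Aubin-Yau second order estimate, with Tsuji's barrier \cite{tsuji}, survives the presence of negative eigenvalues. The theorem of \cite{gm} for smooth volume forms is not used, and it comes out again as a by-product. The spectral gap is obtained from an auxiliary Monge-Amp\`ere equation, an idea taken from \cite{gpss,gt}; Sobolev inequalities in big classes are also proved in \cite{nv}. The example is built on the volume function of Oguiso's threefold \cite{oguiso}, studied by Lesieutre \cite{les}.

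\section{General Facts and Basic Computations}

Let $\mu=\Omega/\int_X\Omega$, and let $\|\cdot\|_p$ be the norm of $L^p(\mu)$. We use the following known facts, in which $[\theta]$ is a big class.

\begin{itemize}
\item[(F1)] \cite{dem,bou2} There is a $\theta$-psh function $\psi\le-1$, called a \emph{barrier}, with $\theta+dd^c\psi\ge\delta\omega_0$ for some $\delta>0$, which is smooth on $\Amp[\theta]$ and tends to $-\infty$ along the analytic set $X\setminus\Amp[\theta]$. If some K\"ahler current in $[\theta]$ has bounded potential near $x$, then $x\in\Amp[\theta]$.

\item[(F2)] \cite{bou1,begz} The volume of a class is the supremum of $\int_X\Theta_{ac}^n$ over its closed positive currents $\Theta$. It is continuous, homogeneous of degree $n$, positive exactly on big classes, and does not decrease when a pseudoeffective class is added. It extends the volume of line bundles. If $\rho_1,\dots,\rho_n$ are $\theta$-psh with minimal singularities, then $\bigwedge_i(\theta+dd^c\rho_i)$ has mass $\vol[\theta]$ on $\Amp[\theta]$.

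\item[(F3)] \cite{begz}, \cite[\S1.4]{dgg} Suppose that $\theta\le A\omega_0$ and that $g\mu$ is a probability measure with $\|g\|_2\le A$. There is a unique $\theta$-psh function $\rho$ with $\sup\rho=0$ and non-pluripolar measure $(\theta+dd^c\rho)^n=\vol[\theta]\,g\mu$. It satisfies $V_\theta-M\le\rho\le V_\theta$, where $M$ depends only on $X,\omega_0,\mu,A$.

\item[(F4)] \cite{egz} Let $\rho$ be bounded and $\theta$-psh near $x$, with $(\theta+dd^c\rho)^n\ge c\,\Omega$ for a constant $c\ge0$. If $w$ is smooth and $\rho-w$ has a local maximum at $x$, then $\theta+dd^cw\ge0$ and $(\theta+dd^cw)^n\ge c\,\Omega$ at $x$.

\item[(F5)] \cite{begz,bbgz} On $\theta$-psh functions with minimal singularities, the Monge-Amp\`ere energy $E$ satisfies
$$E(\rho')-E(\rho)\le\frac1{\vol[\theta]}\int_{\Amp[\theta]}(\rho'-\rho)(\theta+dd^c\rho)^n.$$
\end{itemize}

To treat both flows in part 1), write $\omega_t=\omega_0+s(t)\eta$, where either $s(t)=1-e^{-t}$ and $\kappa=1$, or $s(t)=t$ and $\kappa=0$. Then $\ddot\omega_t=-\kappa\dot\omega_t$.

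Fix $S\in(0,T)$. For the modified flow with $[\omega_\infty]$ big we also allow $S=\infty$; times $t\in[0,S]$ are always finite. With $a=a(t)=s(t)/s(S)$ we have
\begin{equation}\label{segment}
\omega_t=(1-a)\omega_0+a\omega_S.
\end{equation}
Let $\psi$ be a barrier for $\omega_S$ and put $\psi_t=(a+\gamma)\psi$. For small enough constants $\gamma,\delta>0$ and all $t\in[0,S]$,
\begin{equation}\label{barrier}
\omega_t+dd^c\psi_t\ge\delta\omega_0,\qquad \dot\psi_t\le0,\qquad \psi_t\le V_t+\gamma\psi .
\end{equation}
We also arrange that $\omega_S+dd^c\psi$ and $\omega_S+(1-\gamma)dd^c\psi$ are at least $\delta\omega_0$. By \eqref{segment}, $U_S\subset U_t$ for $t\le S$. A barrier for $\omega_t$ still defines a K\"ahler current at slightly later times. Hence $\cU=\bigcup_{S<T}U_S\times[0,S)$, and $\cU$ is open.

Now we define the approximate flow. Choose a smooth nondecreasing function $k$ on $\R$ with $k(x)\ge\max(x,\frac12)$ and $k(x)=x$ for $x\ge1$. For $0<\epsilon\le\frac12$ let
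$$f(x)=\int_1^x\frac{dy}{\epsilon k(y/\epsilon)},\qquad x\in\R .$$
This function is smooth and concave, with $0<f'\le2/\epsilon$. It equals $\log$ on $[\epsilon,\infty)$ and is at least $\log$ on $(0,\infty)$. Moreover
\begin{equation}\label{legendre}
f(x)\le x,\qquad xf'(x)-f(x)\le1+\log f'(x).
\end{equation}
For the second inequality, evaluate the tangent line to $f$ at $x$ at the point $1/f'(x)$, and use $f\ge\log$ there.

For a real $(1,1)$-form $\beta$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ relative to $\omega_0$, set $F(\beta)=\sum f(\lambda_i)$. The \emph{penalized flow} is
\begin{equation}\label{pen}
\dot u=F(\beta)-h,\qquad \beta=\omega_t+dd^cu,\qquad u(0,\cdot)=0 .
\end{equation}
It is parabolic whether or not $\beta$ is positive, and it agrees with \eqref{flow} wherever $\lambda_n\ge\epsilon$. Its solution is denoted by $u^\epsilon$, or just by $u$ until the end of Section 3.

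Put $f_i=f'(\lambda_i)$ and $\cF=\sum f_i$. The function $F$ is smooth and concave. In a unitary frame diagonalizing $\beta$, its first and second derivatives in a direction $\xi$ are
$$L(\xi)=\sum_if_i\xi_{i\bar i},\qquad -\sum_{i,j}c_{ij}|\xi_{i\bar j}|^2,\qquad\text{where } c_{ij}=\frac{f_i-f_j}{\lambda_j-\lambda_i}\ge0,$$
with $c_{ij}=-f''(\lambda_i)$ if $\lambda_i=\lambda_j$. Write $\Box w=\dot w-L(dd^cw)$. Differentiating \eqref{pen} in time gives
\begin{equation}\label{timeder}
\Box\dot u=L(\dot\omega_t),\qquad \Box(\ddot u+\kappa\dot u)\le0 .
\end{equation}
The initial values of $\dot u$ and $\ddot u$ do not depend on $\epsilon$. So, uniformly in $\epsilon$,
\begin{equation}\label{upper}
\ddot u+\kappa\dot u\le C,\qquad \dot u\le C(1+s(t)).
\end{equation}
From \eqref{legendre} and \eqref{barrier} we get, on $U_S\times[0,S]$,
\begin{equation}\label{boxW}
\begin{split}
\Box(u-\psi_t)&=\sum_i\big(f(\lambda_i)-\lambda_if_i\big)-h-\dot\psi_t+L(\omega_t+dd^c\psi_t)\\
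&\ge\delta\cF-\sum_i\log f_i-C .
\end{split}
\end{equation}
Finally, the equation itself limits how negative $\beta$ can be:
\begin{equation}\label{lambdan}
\lambda_n\ge f(\lambda_n)\ge\dot u+h-(n-1)\log\max(\lambda_1,1).
\end{equation}

\section{A Penalized Version}

\subsection{The Largest Eigenvalue and Global Existence}

In the classical estimate for $\log\lambda_1$, the third order terms cancel exactly. Eigenvalues below $\epsilon$ cause a small loss, which we absorb by a bounded correction of the logarithm. Let
$$G(x)=\log x+4x^{-1/2}\quad(x\ge4),\qquad G(x)=G(4)\quad(x\le4).$$
For $x>4$ we have $G'=x^{-1}(1-2x^{-1/2})$ and $G''=-x^{-2}(1-3x^{-1/2})$. Hence
\begin{equation}\label{G}
0<G'(x)\le\frac1x,\qquad -G''(x)\le\frac{1-x^{-1/2}}{x}\,G'(x).
\end{equation}

\begin{lemm}\label{key}
There is a constant $C_0>0$, independent of $\epsilon$ and of time, with the following property. Let $w$ be smooth, and let $G(\lambda_1)-w$ have a local maximum, relative to $t\le t_0$, at a point $(x_0,t_0)$ with $t_0>0$. If $\lambda_1>4$ and $\lambda_n\ge-\sqrt{\lambda_1}$ at this point, then $\Box w\le C_0\cF$ there.
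\end{lemm}

\begin{proof}
Take normal coordinates at $x_0$ for the metric $g$ of $\omega_0$ in which $\beta(x_0,t_0)$ is diagonal, with $\beta_{1\bar1}=\lambda_1$. The smooth function $b=\beta_{1\bar1}/g_{1\bar1}$ is at most $\lambda_1$, with equality at the point. Since $G$ is nondecreasing, $G(b)-w$ also has a local maximum there, so $\Box w\le\Box G(b)$.

Let $\nabla$ be the connection of $\omega_0$. Since $\beta$ is closed and $|\lambda_i|\le\lambda_1$, at the point we have
$$b_i=\nabla_i\beta_{1\bar1}=\nabla_1\beta_{i\bar1},\qquad b_{i\bar i}=\nabla_{\bar1}\nabla_1\beta_{i\bar i}+O(\lambda_1),$$
where the error comes from the curvature of $\omega_0$. Two derivatives of \eqref{pen} give
$$\dot b=(\dot\omega_t)_{1\bar1}-h_{1\bar1}+\sum_if_i\nabla_{\bar1}\nabla_1\beta_{i\bar i}-\sum_{i,j}c_{ij}|\nabla_1\beta_{i\bar j}|^2 .$$
Keep only the terms $j=1$ in the last sum. As $\lambda_1\cF\ge\lambda_1f_1=1$, we obtain
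$$\Box b\le C_0\lambda_1\cF-\sum_ic_{i1}|b_i|^2 .$$
If $\lambda_i\ge\epsilon$, then $c_{i1}=f_i/\lambda_1$. If $\lambda_i<\epsilon$, then $f_i\ge1$, and
$$c_{i1}=\frac{f_i-\lambda_1^{-1}}{\lambda_1-\lambda_i}\ge f_i\,\frac{1-\lambda_1^{-1}}{\lambda_1+\sqrt{\lambda_1}}=f_i\,\frac{1-\lambda_1^{-1/2}}{\lambda_1}.$$
In both cases \eqref{G} gives $-G''f_i\le G'c_{i1}$. Therefore
$$\Box G(b)=G'\,\Box b-G''\sum_if_i|b_i|^2\le C_0\cF.\qedhere$$
\end{proof}

\begin{prop}
For each $\epsilon$, the flow \eqref{pen} has a smooth solution on $X\times[0,\infty)$.
\end{prop}

\begin{proof}
Short time existence is standard. Consider a bounded interval of existence, and allow constants to depend on it and on $\epsilon$. Since $\cF\le2n/\epsilon$, \eqref{timeder} bounds $|\dot u|$, and hence $|u|$. By \eqref{lambdan}, the two inequalities assumed in Lemma \ref{key} hold wherever $\lambda_1$ is large.

Take $w=Bt$ with $B>2nC_0/\epsilon$. The conclusion of the lemma is then impossible, so $\lambda_1$ is bounded at a maximum of $G(\lambda_1)-Bt$. Thus $\lambda_1\le C$ everywhere, and $\lambda_n\ge-C$ by \eqref{lambdan}. Lemma \ref{higher} below bounds all derivatives, so the solution extends.
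\end{proof}

\subsection{Uniform Estimates}

All our lower bounds for the potential come from one comparison.

\begin{lemm}\label{comp}
Let $\rho\le0$ be $\omega_S$-psh with minimal singularities, and suppose $(\omega_S+dd^c\rho)^n\ge c\,\Omega$ on $U_S$, with $c\ge0$. If $u_{t_1}\ge a(t_1)\rho+b$ for a constant $b$, then for $t\in[t_1,S]$,
$$u_t\ge a(t)\rho+b+\int_{t_1}^t\ell(\tau)\,d\tau,\qquad \ell=\log\big(c\,a^n+e^{-\sup h}(1-a)^n\big).$$
Here $a(0)\rho$ means $0$.
\end{lemm}

\begin{proof}
Choose a barrier $\psi'\le\rho$. For $0<\sigma<1$ put $\rho_\sigma=(1-\sigma)\rho+\sigma\psi'$ and $e_\sigma=-n\log(1-\sigma)>0$. For $t_2<S$, the lower semicontinuous function
$$u-a\rho_\sigma-\int_{t_1}^t\ell+2e_\sigma(t-t_1)$$
attains its minimum on $X\times[t_1,t_2]$. Suppose this happens at a time later than $t_1$. The point then lies in $U_S$, and $\dot u\le\ell-2e_\sigma$ there because $\dot a\rho_\sigma\le0$.

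By (F4), the form $\xi=\omega_S+a^{-1}dd^cu$ is nonnegative at this point, and $\xi^n\ge(1-\sigma)^nc\,\Omega$. So $\beta=(1-a)\omega_0+a\xi$ is positive, and $f\ge\log$ gives $\dot u\ge\log(\beta^n/\Omega)\ge\ell-e_\sigma$. This is a contradiction.

Thus the minimum is attained at $t_1$ and is at least $b$. Letting $\sigma\to0$ and $t_2\to S$ proves the claim on $U_S$. An inequality between quasi-psh functions which holds almost everywhere holds everywhere.
\end{proof}

For $S<\infty$, take $\rho=V_S$ and $c=t_1=b=0$. Since $1-a(t)\ge e^{-S}(S-t)/S$, the integral of $\ell$ over $[0,S]$ is at least $-C(S+S^2)$. As $S$ is arbitrary,
\begin{equation}\label{lower}
u^\epsilon_t\ge V_t-C(t+t^2),\qquad 0\le t<T.
\end{equation}
For $S=\infty$ we always normalize $\int_X\Omega=\vol[\omega_\infty]$. Let $\varphi_0$ be the solution of $(\omega_\infty+dd^c\varphi_0)^n=\Omega$ given by (F3). Take $\rho=\varphi_0$ and $c=1$. Since $\log(1-e^{-t})$ is integrable on $(0,\infty)$,
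\begin{equation}\label{lowerinf}
u^\epsilon_t\ge(1-e^{-t})\varphi_0-C,\qquad t\ge0.
\end{equation}
In either case there is a constant $K_0$, independent of $\epsilon$, such that
$$W=u^\epsilon-\psi_t+K_0\ge0\quad\text{on }U_S\times[0,S].$$

\begin{prop}\label{uniform}
There is a constant $C$ such that, for all small $\epsilon$, on $U_S\times[0,S]$,
$$\dot u\ge-C(1+W),\qquad \lambda_1\le e^{C(1+W)},\qquad f(\lambda_n)\ge-C(1+W).$$
\end{prop}

\begin{proof}
We work on a compact interval $[0,t_1]\subset[0,S]$, with constants independent of $t_1$. Since $W\to+\infty$ along $X\setminus U_S$, the extrema below are attained in $U_S\times[0,t_1]$. The function $\frac\delta2x-\log x$ is bounded below and proper on $(0,\infty)$. By \eqref{boxW}, this gives the pointwise implication
\begin{equation}\label{pinch}
\Box W\le\tfrac\delta2\cF\quad\Longrightarrow\quad C^{-1}\le f_i\le C\ \text{ for all }i.
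\end{equation}
If $\epsilon<1/C$, the conclusion forces $\lambda_i=1/f_i\in[C^{-1},C]$.

Choose $\tau>0$ with $\tau\dot\omega_t\ge-\frac\delta2\omega_0$ for all $t$. At a minimum of $W+\tau\dot u$ with $t>0$, \eqref{timeder} shows that \eqref{pinch} applies, so $\dot u\ge-C$ there. At $t=0$ we have $\dot u=-h$. Since $W\ge0$, it follows that $W+\tau\dot u\ge-C$ everywhere. This is the first estimate.

Next let $A=2C_0/\delta$, and consider a maximum point of $Q=G(\lambda_1)-AW$. We may assume $Q>G(4)$ there. Then $\lambda_1>4$, so $t>0$, and also $AW\le G(\lambda_1)$. The first estimate and \eqref{lambdan} give
$$\lambda_n\ge-C(1+\log\lambda_1).$$
So either $\lambda_1\le C$, or Lemma \ref{key} applies with $w=AW$. In the second case \eqref{pinch} again gives $\lambda_1\le C$. Hence $Q\le C$ everywhere, which is the second estimate. The third follows from \eqref{lambdan}.
\end{proof}

\section{Main Interest: Big Classes}

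\subsection{Finite Time}

We prove part 1) of Theorem \ref{main}. For $S<\infty$, \eqref{upper} bounds $W$ on compact subsets of $U_S\times[0,S]$, uniformly in $\epsilon$. On such a set, Proposition \ref{uniform} gives $f(\lambda_n)\ge-C>\log\epsilon$ for small $\epsilon$, and so $\lambda_n>\epsilon$. Thus $u^\epsilon$ solves the original equation \eqref{flow} there, with $C^{-1}\omega_0\le\beta\le C\omega_0$.

Lemma \ref{higher} bounds all derivatives locally for $t>0$. On a fixed short initial interval, every $u^\epsilon$ equals the classical solution of \eqref{flow}. Hence a subsequence converges locally smoothly on $\cU$ to a solution, which from now on is denoted by $u$. Each $u_t$ is bounded above, so it extends to an $\omega_t$-psh function on $X$. By \eqref{upper} and \eqref{lower}, $|u_t-V_t|\le C(t+t^2)$.

For uniqueness, let $u,u'$ be two solutions as in the theorem. Fix $S<T$ and $0<\sigma<1$, and consider
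$$Q=u-(1-\sigma)u'-\sigma\psi_t+B\sigma t\quad\text{on }U_S\times[0,S].$$
By \eqref{barrier}, $Q\ge-C-\sigma\gamma\psi$, so $Q$ attains its minimum. At a minimum with $t>0$ we have $\tilde\omega_t\ge(1-\sigma)\tilde\omega'_t+\sigma\delta\omega_0$. Concavity of $\log\det$ then gives $\dot Q\ge\sigma(B+n\log\delta-h)$. For $B$ large, independently of $\sigma$, this is positive, which is impossible. So $Q\ge0$, as it is at $t=0$. Letting $\sigma\to0$ gives $u\ge u'$, and equality follows by symmetry.

If $u$ is bounded near $(x,t)$, then $V_S$ is bounded near $x$ for some $S>t$. By \eqref{segment}, $\omega_t+a(t)dd^cV_S$ is a K\"ahler current, so $x\in U_t$ by (F1). This proves the maximality of $\cU$.

Finally let $T<\infty$. The class $[\omega_T]$ is pseudoeffective, and $V_t\ge\frac{s(t)}{s(T)}V_T\ge V_T$. By \eqref{upper}, $u_t-Ct$ is decreasing. So $u_t$ converges in $L^1$ to an $\omega_T$-psh function which is at least $V_T-C$. Part 1) is proved.

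\subsection{Infinite Time Limit}

For the rest of this section $[\omega_\infty]$ is big, $S=\infty$ and $U=U_\infty$. Put $\bv_t=\vol[\omega_t]$, so that $\int_X\Omega=\bv_\infty$. The class $[\omega_\infty]-\delta[\omega_0]$ is pseudoeffective, so (F2) gives $(1-e^{-t})^n\le\bv_t/\bv_\infty\le(1+e^{-t}/\delta)^n$. Hence
\begin{equation}\label{mass}
\int e^{\dot u}\,d\mu=\frac{\bv_t}{\bv_\infty}=1+O(e^{-t}).
\end{equation}
Integrating in time,
\begin{equation}\label{identity}
\int u_t\,d\mu+\int_0^t\!\!\int(e^{\dot u}-1-\dot u)\,d\mu\,d\tau=\int_0^t\Big(\frac{\bv_\tau}{\bv_\infty}-1\Big)d\tau .
\end{equation}
The right side converges as $t\to\infty$, and $e^x-1-x\ge0$. Thus $\sup u_t\le\int u_t\,d\mu+C\le C$. Now pass to the limit $\epsilon\to0$ in \eqref{upper}, \eqref{lowerinf} and Proposition \ref{uniform}. On $U\times[0,\infty)$ we get
\begin{equation}\label{alltime}
\varphi_0-C\le u\le C,\qquad C\psi\le\dot u\le C,\qquad e^{C\psi}\omega_0\le\tilde\omega_t\le e^{-C\psi}\omega_0 .
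\end{equation}
By Lemma \ref{higher}, all derivatives of $u$ are bounded on compact subsets of $U$, uniformly in time.

Since $\int u_t\,d\mu$ is bounded below, both terms on the left of \eqref{identity} converge. Together with the derivative bounds, this forces $\dot u\to0$ locally uniformly on $U$. Every subsequential limit of $u_t$ is therefore smooth on $U$, has minimal singularities by \eqref{alltime}, and solves the same equation as $\varphi_0$. By (F3) it is $\varphi_0$ plus a constant, and the constant is fixed by $\lim\int u_t\,d\mu$.

Call this limit $\varphi$. We have shown that $u_t\to\varphi$ in $L^1$ and in $C^\infty_{loc}(U)$, and that $\hat\omega=\omega_\infty+dd^c\varphi$ is K\"ahler on $U$ with $\hat\omega^n=\Omega$.

\subsection{Heat Flow of the Limit Metric}

Let $\Delta=\operatorname{tr}_{\hat\omega}dd^c$ and $\cD(\phi)=\int_U|\partial\phi|^2_{\hat\omega}\,d\mu$. Let $H$ be the completion of $C_c^\infty(U)$ for $\cD(\phi)+\|\phi\|_2^2$, and let $P_t$ be the associated heat semigroup. It is a strongly continuous contraction semigroup on $L^1$ as well as on $L^2$ \cite{davies}. Write $\Pi\phi=\int\phi\,d\mu$.

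\begin{lemm}\label{parts}
If $v$ is smooth and bounded on $U$ and $\Delta v\in L^1$, then $v\in H$ and $\cD(v,\phi)=-\int\phi\,\Delta v\,d\mu$ for all bounded $\phi\in H$. In particular $1\in H$ and $P_t1=1$.
\end{lemm}

\begin{proof}
Since $(1-\gamma)\psi\le\varphi+C$, the function $\xi=\varphi-\psi+C$ is a nonnegative smooth exhaustion of $U$. It satisfies $\Delta\xi\le n$, so
$$\int_{\{\xi<R\}}|\partial\xi|^2d\mu=\int(R-\xi)_+\Delta\xi\,d\mu\le nR.$$
Composing $\xi/R$ with a fixed cutoff gives $\chi_R\in C_c^\infty(U)$ with $0\le\chi_R\le1$, $\chi_R\to1$ and $\cD(\chi_R)\to0$. Integration by parts yields
$$\int\chi_R^2|\partial v|^2d\mu\le2\|v\|_\infty\|\Delta v\|_1+4\|v\|_\infty^2\cD(\chi_R).$$
So $\cD(v)<\infty$ and $\chi_Rv\to v$ in $H$. The formula holds for $\phi\in C_c^\infty(U)$, and every bounded $\phi\in H$ is a limit in $H$ of uniformly bounded functions of this kind.
\end{proof}

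\begin{lemm}\label{heat}
The operator $-\Delta$ has discrete spectrum and bounded eigenfunctions, and its kernel consists of the constants. If $\Lambda$ is its first positive eigenvalue and $p=4n/(4n-1)$, then
$$\|P_t-\Pi\|_{L^1\to L^p}\le C(1+t^{-1/2})e^{-\Lambda t}.$$
\end{lemm}

\begin{proof}
Let $O\subset U$ be open, with $0<\nu=\mu(O)\le\frac12$. Let $g$ be the probability density which equals $\nu^{-1/2}$ on $O$ and is constant elsewhere. Then $\|g\|_2^2\le2$. Let $\rho$ be the corresponding solution in (F3), for $\theta=\omega_\infty$. We can write $z=\varphi-\rho+M'$ with $1\le z\le M''$, where the constants do not depend on $O$.

Let $\phi_1>0$ be the first Dirichlet eigenfunction of a smooth domain $O'\Subset O$, with eigenvalue $\Lambda'$. As $z$ is lower semicontinuous, we may scale $\phi_1$ so that $\phi_1\le z$, with equality at some $x\in O'$. Then $\rho-(\varphi-\phi_1)$ has a local maximum at $x$. By (F4) and the arithmetic-geometric mean inequality,
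$$n+\Lambda'M''\ge n-\Delta\phi_1(x)\ge n\nu^{-1/(2n)}.$$
Thus $\Lambda'\ge c\,\nu^{-1/(2n)}$. It follows that
\begin{equation}\label{FK}
\|w\|_2^2\le C\mu(w>0)^{1/(2n)}\,\cD(w)
\end{equation}
for every bounded locally Lipschitz $w\ge0$ on $U$ with $\mu(w>0)\le\frac12$. Indeed, one applies the eigenvalue bound to $\chi_R(w-R^{-1})_+$, which has compact support in $\{w>0\}$, and lets $R\to\infty$.

Apply \eqref{FK} to $(w-b)_+$ with $b=\|w\|_2^2/(4\|w\|_1)$. Using $w^2\le(w-b)_+^2+2bw$ and $\mu(w>b)\le\|w\|_1/b$, we get $\|w\|_2^{2+1/n}\le C\cD(w)\|w\|_1^{1/n}$. For $\phi\in C_c^\infty(U)$ with median $b_0$, take $w=(\phi-b_0)_\pm$. The mean minimizes the $L^2$ distance to constants and the median minimizes the $L^1$ distance, so
$$\|\phi-\Pi\phi\|_2^{2+1/n}\le C\,\cD(\phi)\,\|\phi-\Pi\phi\|_1^{1/n}.$$
This Nash inequality extends to $H$, and shows that the kernel consists of constants.

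For $\|\phi\|_1\le1$, the function $y(t)=\|(P_t-\Pi)\phi\|_2^2$ therefore satisfies $y'\le-cy^{1+1/(2n)}$. Hence $\|P_t-\Pi\|_{L^1\to L^2}\le Ct^{-n}$. By duality $P_t$ maps $L^2$ boundedly to $L^\infty$, so it is Hilbert-Schmidt with bounded eigenfunctions. The stated bound follows for $t\le1$ by interpolation with $\|P_t-\Pi\|_{L^1\to L^1}\le2$, and for $t\ge1$ from the spectral theorem.
\end{proof}

\subsection{Rate of Convergence}

The difference $u-\varphi$ may be unbounded, and it compares potentials in different classes. We first replace it by a bounded function in the limiting class.

\medskip\noindent\emph{Step 1: truncation.} Choose $B\ge1$ with $\omega_0-\omega_\infty\le B\delta\omega_0$, and put $\sigma=Be^{-t}$. Fix an integer $t_0$ such that $\sigma\le\frac12$ for $t\ge t_0$, and consider only such times. Let
$$y=(1-\sigma)u+\sigma\psi-\varphi .$$
By the choice of $B$,
\begin{equation}\label{ypos}
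\hat\omega+dd^cy\ge(1-\sigma)\tilde\omega_t .
\end{equation}
In the same way $(1-\sigma)u+\sigma(1-\gamma)\psi$ is $\omega_\infty$-psh. It is uniformly bounded above, and so it is at most $\varphi+C$. With \eqref{alltime} this gives
\begin{equation}\label{ybound}
-C_1(1+\sigma|\psi|)\le y\le C-\gamma\sigma|\psi|,\qquad |u-\varphi|\le C(1+\sigma|\psi|).
\end{equation}
Integrating $\ddot u+\dot u\le C$ twice gives $u_{t+1}-u_t\le(1-e^{-1})\dot u_t+C$. Therefore
\begin{equation}\label{dotbound}
-C(1+\sigma|\psi|)\le\dot u\le C .
\end{equation}
(If $\varphi$ is bounded, then so is $u$, and the same inequality gives $|\dot u|\le C$. This contains the volume form bound of \cite{zhang}.)

Let $\zeta$ be a smooth convex function with $\zeta(x)=x$ for $x\ge-2C_1$ which is constant for $x\le-2C_1-1$. Define $v$ and $q$ on $U\times[t_0,\infty)$ by
$$v=\zeta(y),\qquad (\hat\omega+dd^cv)^n=q\,\hat\omega^n .$$
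Since $0\le\zeta'\le1$ and $\zeta''\ge0$, we have $\hat\omega+dd^cv\ge0$. We claim that
\begin{equation}\label{v}
|v|+|\dot v|\le C,\qquad |v-(u-\varphi)|+|\dot v-\dot u|\le Ce^{-t}|\psi|,\qquad \|q-e^{\dot u}\|_1\le Ce^{-t}.
\end{equation}

Note that $\dot y=(1-\sigma)\dot u+\sigma(u-\psi)$. Where $\zeta'(y)\neq0$, \eqref{ybound} gives $\sigma|\psi|\le C$, so the first claim follows from \eqref{dotbound}. On the open set $O_t=\{\sigma|\psi|<1\}$ we have $v=y$, and the second claim follows from \eqref{alltime}. Outside $O_t$ it follows from \eqref{ybound}, \eqref{dotbound} and $1\le\sigma|\psi|$.

For the third, $\varphi+v$ extends to an $\omega_\infty$-psh function with minimal singularities, so $\int q\,d\mu=1$ by (F2). On $O_t$ we have $q\ge(1-\sigma)^ne^{\dot u}$ by \eqref{ypos}, while $\mu(U\setminus O_t)\le\sigma\|\psi\|_1$. As $e^{\dot u}\le C$, this gives $\|(e^{\dot u}-q)_+\|_1\le Ce^{-t}$. The third claim now follows from \eqref{mass}.

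\medskip\noindent\emph{Step 2: the error in the linear equation.} Put
$$g=\dot v-\Delta v,\qquad m(t)=\Pi v_t,\qquad N(t)=\|v_t-m(t)\|_p,\qquad d(t)=\|1-e^{\dot u}\|_{4n}.$$
The exponents $p$ and $4n$ are conjugate. By Subsection 4.2 and bounded convergence, $m(t)\to0$ and $d(t)\to0$.

We have $\Delta v\ge-n$, and $\int\Delta v\,d\mu=0$ by (F2). So $\Delta v\in L^1$ and $\Pi g=m'$. On $O_t$, $\Delta v\ge\log q\ge\dot u+n\log(1-\sigma)$, and outside $O_t$ we have $g\le C$. Hence $g\le Ce^{-t}|\psi|$ on $U$. This one-sided bound gives $\|g\|_1\le-m'+Ce^{-t}$, and so
\begin{equation}\label{Gamma}
0\le\int_t^\infty\|g_\tau\|_1\,d\tau\le m(t)+Ce^{-t}.
\end{equation}

Next we show that $m$ is of higher order. Let $E(t)=E(\varphi+v_t)-E(\varphi)$. By (F5) and \eqref{v}, this function is Lipschitz and $\int vq\,d\mu\le E(t)\le m(t)$. Applying (F5) to backward difference quotients, we get for almost every $t$
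$$E'(t)\ge\int\dot v\,q\,d\mu\ge\int\dot u\,e^{\dot u}d\mu-Ce^{-t}\ge\int(e^{\dot u}-1)\,d\mu-Ce^{-t}\ge-Ce^{-t}.$$
Since $\limsup_{t\to\infty}E(t)\le0$, it follows that $\int vq\,d\mu\le E(t)\le Ce^{-t}$. Using $\int q\,d\mu=1$, \eqref{v} and H\"older's inequality,
\begin{equation}\label{m}
m(t)\le\int(v-m)(1-q)\,d\mu+Ce^{-t}\le d(t)N(t)+Ce^{-t}.
\end{equation}

\medskip\noindent\emph{Step 3: iteration.} By Lemma \ref{parts}, the equation $\dot v=\Delta v+g$ can be tested against each eigenfunction of $\Delta$. An $L^1$ function is determined by these pairings, because $P_t$ maps $L^1$ to $L^2$ and tends strongly to the identity. So Duhamel's formula holds:
\begin{equation}\label{duhamel}
v_t=P_{t-t_1}v_{t_1}+\int_{t_1}^tP_{t-\tau}\,g_\tau\,d\tau,\qquad t_0\le t_1\le t .
\end{equation}
For integers $j\ge t_0$ let $N_j=\int_j^{j+1}N\,dt$ and $d_j=\sup_{[j,j+1]}d$. Take $t_1=t_0$, apply Lemma \ref{heat}, and integrate over $[j,j+1]$. This gives
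$$N_j\le Ce^{-\Lambda j}+C\sum_{i=t_0}^je^{-\Lambda(j-i)}\int_i^{i+1}\|g_\tau\|_1\,d\tau .$$
For $i>t_0$, the last integral is at most $d_{i-1}N_{i-1}+Ce^{-i}$, as one sees by averaging \eqref{Gamma} and \eqref{m} over $[i-1,i]$. Also $\sum_{i=t_0}^je^{-\Lambda(j-i)}e^{-i}\le Cr(j)$, and $e^{\Lambda t}r(t)$ is nondecreasing. Therefore
$$\frac{N_j}{r(j)}\le C+C\sum_{i=t_0}^{j-1}d_i\,\frac{N_i}{r(i)},$$
and the discrete Gronwall inequality gives
\begin{equation}\label{gronwall}
N_j\le C\,r(j)\exp\Big(C\sum_{i=t_0}^{j-1}d_i\Big).
\end{equation}
By \eqref{Gamma}, \eqref{m} and \eqref{duhamel}, we also have $\|v_t\|_1\le CN(t_1)+Ce^{-t_1}$ for $t\ge t_1$. Averaging in $t_1$ and using \eqref{v},
\begin{equation}\label{L1}
\|u_t-\varphi\|_1\le C(N_j+e^{-j}),\qquad t\ge j+1 .
\end{equation}

As $d_i\to0$, \eqref{gronwall} and \eqref{L1} already show that $\|u_t-\varphi\|_1\le Ce^{-2ct}$ for some $c>0$. Since $\ddot u\le C-\dot u\le C|\psi|$, for $0<\tau\le1$ we have
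$$\frac{u_{t+\tau}-u_t}{\tau}-C\tau|\psi|\le\dot u_t\le\frac{u_t-u_{t-\tau}}{\tau}+C\tau|\psi| .$$
The choice $\tau=e^{-ct}$ gives $\|\dot u\|_1\le Ce^{-ct}$. Because $|1-e^{\dot u}|\le C\min(1,|\dot u|)$, the sequence $d_i$ decays exponentially, and so it is summable. Returning to \eqref{gronwall} and \eqref{L1}, we conclude that
$$\|u_t-\varphi\|_1\le C\,r(t).$$

Finally, $w=u-\varphi$ solves the linear equation
$$\dot w=b^{i\bar j}\big(w_{i\bar j}+e^{-t}(\omega_0-\omega_\infty)_{i\bar j}\big),\qquad (b^{i\bar j})=\int_0^1\big((1-\tau)\hat\omega+\tau\tilde\omega_t\big)^{-1}d\tau .$$
On compact subsets of $U$ the coefficients are uniformly elliptic and bounded in every $C^k$. Interior parabolic estimates bound $\|w_t\|_{C^k(K)}$ by $C\int_{t-1}^{t+1}\|w_\tau\|_1\,d\tau+Ce^{-t}$. This is the estimate in part 2).

\medskip\noindent\emph{Step 4: the rate is attained.} Given $\Lambda>0$, scale a closed Riemann surface $(X,\hat\omega)$ so that its first eigenvalue is $\Lambda$. Let $\phi$ be a corresponding eigenfunction with $\|\phi\|_2=1$. Take $\Omega=\omega_\infty=\hat\omega$ and $\omega_0=(1-\varepsilon\phi)\hat\omega$, with $\varepsilon>0$ small. Then $\varphi$ is constant, and $\rho=\tilde\omega_t/\hat\omega$ satisfies
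$$\dot\rho=\Delta\log\rho+\varepsilon e^{-t}\phi.$$
The maximum principle gives $|\rho-1|\le C\varepsilon$. The Poincar\'e inequality then gives $\frac{d}{dt}\|\rho-1\|_2\le-(1-C\varepsilon)\Lambda\|\rho-1\|_2+\varepsilon e^{-t}$. So $\|\rho-1\|_2\le C\varepsilon e^{-bt}$, where $b=\frac23\min(1,\Lambda)$. Hence $c(t)=\int u\phi\,d\mu$ satisfies
$$c'=\int\phi\log\rho\,d\mu=-\Lambda c-\varepsilon e^{-t}+O(\varepsilon^2e^{-2bt}),\qquad c(0)=0 .$$
Thus $c(t)=-\varepsilon\int_0^te^{-\Lambda(t-\tau)}e^{-\tau}d\tau+O(\varepsilon^2r(t))$. For small $\varepsilon$ and $t\ge1$, this shows that $\|u_t-\varphi\|_1$ is at least a positive multiple of $r(t)$. Products with a small flat torus give examples in every dimension. Part 2) is proved.

\section{Collapsed Case: A Flow without a Limit}

We use a torus action, for which the image of $\tilde\omega_t^n$ under the moment map is determined by the class $[\omega_t]$. We choose classes for which this image oscillates, and show that a convergent flow cannot follow the oscillation.

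\subsection{The Classes}

Let $Y\subset\mathbb P^3\times\mathbb P^3$ be a general complete intersection of divisors of bidegrees $(1,1)$, $(1,1)$, $(2,2)$. We recall the following from \cite{oguiso,les}. The two hyperplane classes $H_1,H_2$ form a basis of $N^1(Y)$. The big cone is $\{aD_++bD_-:a,b>0\}$, where
$$D_\pm=\tfrac12\big((1\pm\sqrt2)H_1+(1\mp\sqrt2)H_2\big).$$
There is a birational self-map of $Y$, an isomorphism in codimension one, which multiplies $D_\pm$ by $(17+12\sqrt2)^{\pm1}$.

This map preserves volumes. Hence
$$\vol_Y(aD_++bD_-)=(ab)^{3/2}\,p\big(\log(a/b)\big),\qquad a,b>0,$$
where $p$ is positive, continuous and periodic. If $aD_++bD_-=x_1H_1+x_2H_2$, then $8ab=x_1^2+6x_1x_2+x_2^2$. The nef classes $H_1$ and $H=H_1+H_2=D_++D_-$ have volumes $2$ and $40$. Since $2\ne40/8^{3/2}$, the function $p$ is not constant.

Let $Z$ be the square of an elliptic curve. Symmetric integer $2\times2$ matrices define classes of line bundles on $Z$. The volume is twice the determinant for positive definite matrices, and zero for all others. Put
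$$\iota(x_1H_1+x_2H_2)=\begin{pmatrix}x_1+5x_2&2x_2\\2x_2&x_1+x_2\end{pmatrix}.$$
Then $\vol_Z\iota(aD_++bD_-)$ is $16ab$ for $a,b>0$, and zero otherwise.

On $B=Y\times Z$, write $(D,D')$ for the sum of the pullbacks of $D$ and $\iota D'$. Its volume is $10\vol_Y(D)\vol_Z(\iota D')$. Choose line bundles $L_i$ of class $(H_i,-H_i)$. Identify $\R^2$ with $N^1(Y)$ by the basis $H_1,H_2$, so that $L_m=m_1L_1+m_2L_2=(m,-m)$. Our manifold is the sevenfold
$$\pi:X=\mathbb P(\mathcal O\oplus L_1)\times_B\mathbb P(\mathcal O\oplus L_2)\longrightarrow B,$$
with the fibrewise action of $(S^1)^2$.

We identify a line bundle with the class of its curvature form, which changes volumes only by fixed factors. Let $X^\circ\subset X$ be the open set of pairs of nonzero vectors $z_i\in L_i^*$. Fix Hermitian metrics and set $\xi_i=\log|z_i|^2$, so that $dd^c\xi_i$ is the pullback of the curvature of $L_i$. For a rectangle $R=[a_1,b_1]\times[a_2,b_2]$ put
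$$\Psi_R=\sum_i\big(a_i\xi_i+(b_i-a_i)\log(1+e^{\xi_i})\big)=\max_{m\in R}\,m\cdot\xi+O(1).$$
If $\beta$ is a smooth form representing a real divisor class on $B$, then $\pi^*\beta+dd^c\Psi_R$ extends smoothly to $X$ and is positive on the fibres. Its class $\alpha(\beta,R)$ satisfies
\begin{equation}\label{volformula}
\vol\alpha(\beta,R)=c_0\int_R\vol_B([\beta]+L_m)\,dm
\end{equation}
for a fixed $c_0>0$. This is the usual formula for split projective bundles. For rational data, the sections of $k\alpha(\beta,R)$ decompose into the spaces $H^0(B,k([\beta]+L_m))$ with $m\in R\cap k^{-1}\mathbb Z^2$, which gives a Riemann sum. The general case follows by continuity.

Let $R_0=[-2,2]^2$. Let $\beta_\infty$ represent $(D_+,D_+)$, and let $\omega_B$ be a K\"ahler form in $(H,H)$. Set
$$\beta_t=\beta_\infty+\varepsilon\,\omega_B,\qquad \varepsilon=Ae^{-t},\qquad \omega_t'=\pi^*\beta_t+dd^c\Psi_{R_0},$$
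with $A$ so large that $\omega_0'$ is K\"ahler. For $m=xD_++\varepsilon yD_-$,
$$[\beta_t]+L_m=\big((1+\varepsilon+x)D_++\varepsilon(1+y)D_-,\ (1+\varepsilon-x)D_++\varepsilon(1-y)D_-\big).$$
This class is big exactly when $|x|<1+\varepsilon$ and $|y|<1$. For large $t$ this region lies in $R_0$. By \eqref{volformula}, $[\omega_t']$ is big and its volume tends to zero. So $[\omega_\infty']$ is pseudoeffective and not big.

Let $\nu_t$ be the probability measure on $\R^2$ proportional to $\vol_B([\beta_t]+L_m)\,dm$. Integrating out $y$, we see that the distribution of $x$ under $\nu_t$ differs by $o(1)$ in $L^1$ from the probability density on $(-1,1)$ proportional to
\begin{equation}\label{density}
(1+x)^{3/2}(1-x)\,\tilde p\big(t-\log A+\log(1+x)\big),
\end{equation}
where
$$\tilde p(z)=\int_{-1}^1(1+y)^{3/2}(1-y)\,p\big(z-\log(1+y)\big)\,dy .$$
The function $\tilde p$ is positive, continuous and periodic. Its Fourier coefficient at frequency $k$ is that of $p$ multiplied by
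$$\int_{-1}^1(1+y)^{3/2-ik}(1-y)\,dy=\frac{2^{7/2-ik}}{(\frac52-ik)(\frac72-ik)}\ne0 .$$
So $\tilde p$ is not constant.

If the normalized densities \eqref{density} were independent of $t$, then for each $w\le0$ the ratio $\tilde p(z+w)/\tilde p(z)$ would be independent of $z$. Evaluating at a maximum and at a minimum of $\tilde p$ would show that the ratio is $1$, a contradiction. Hence there is a continuous function $\phi$ on $\R^2$, depending only on $x$ and with $|\phi|\le1$, such that
\begin{equation}\label{Phi}
\int\phi\,d\nu_t=\Phi(t)+o(1),\qquad \Phi\text{ continuous, periodic and not constant.}
\end{equation}

\subsection{The Flow}

Let $\Omega=\mu$ be an invariant volume form of mass one. Run \eqref{flow} with $\omega_t=\sigma\omega_t'$, where $\sigma>0$ is a small constant to be chosen. Here $T=\infty$, and $u$ is invariant by uniqueness. Set
$$\mu_t=\frac{\tilde\omega_t^n}{\bv_t}=\frac{e^{\dot u}}{\bv_t}\,\mu,\qquad \Psi=\Psi_{R_0}+\sigma^{-1}u_t,\qquad \mathbf m_t=\frac{\partial\Psi}{\partial\xi},$$
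where $\bv_t=\vol[\omega_t]$. The probability measure $\mu_t$ and the moment map $\mathbf m_t$ are considered on $U_t\cap X^\circ$.

\begin{lemm}\label{DH}
For large $t$, $(\mathbf m_t)_*\mu_t=\nu_t$.
\end{lemm}

\begin{proof}
For $m\in\R^2$ let $\Psi_m^*=\inf_\xi(\Psi-m\cdot\xi)$, a function on $B$. Taking $\xi=0$ shows that it is bounded above, uniformly in $m$. By Kiselman's minimum principle \cite{kis}, $\Psi_m^*+m\cdot\xi$ is either $\pi^*\beta_t$-psh on $X^\circ$ or identically $-\infty$.

Given a rectangle $R$, let $\Psi'$ be the upper semicontinuous regularization of $\sup_{m\in R}(\Psi_m^*+m\cdot\xi)$. Then $\Psi'\le\Psi$ and $\Psi'\le\Psi_R+C$. Since $\Psi$ is convex in $\xi$, we have $\Psi'=\Psi$ on the open set $\{\mathbf m_t\in\operatorname{int}R\}$. If this set is not empty, $\Psi'$ defines a closed positive current in $\alpha(\beta_t,R)$. By (F2) and \eqref{volformula},
$$\mu_t(\mathbf m_t\in\operatorname{int}R)\le\frac{\vol\alpha(\beta_t,R)}{\vol\alpha(\beta_t,R_0)}=\nu_t(R).$$
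As $R$ is arbitrary and $\nu_t$ has a density, $(\mathbf m_t)_*\mu_t\le\nu_t$. Both measures have mass one.
\end{proof}

\begin{lemm}\label{entropy}
Let $t_k=k\sqrt\sigma$, and let $\|\cdot\|$ be the total variation norm. There is a constant $C_2$, independent of $\sigma$, such that
$$\limsup_{k\to\infty}\frac1{t_k}\int_0^{t_k}\|\mu_t-\mu\|\,dt\le C_2\,\sigma^{1/4}.$$
\end{lemm}

\begin{proof}
Let $\rho_k$ solve $(\omega_{t_k}+dd^c\rho_k)^n=\bv_{t_k}\mu$ with $\sup\rho_k=0$. Apply (F3) to $\omega'_{t_k}$ and rescale. This gives
$$\rho_k\ge V_{t_k}-\sigma M\ge\frac{s(t_k)}{s(t_{k+1})}\,\rho_{k+1}-\sigma M,$$
with $M$ independent of $k$ and $\sigma$. Use Lemma \ref{comp} on each interval $[t_k,t_{k+1}]$, with $S=t_{k+1}$ and $\rho=\rho_{k+1}$. By induction $u^\epsilon_{t_k}\ge\rho_k+b_k$, where $b_0=0$ and
$$b_{k+1}=b_k-\sigma M+\int_{t_k}^{t_{k+1}}\big(\log\bv_{t_{k+1}}+n\log(1-e^{-t})\big)\,dt .$$
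The same bound then holds for $u$.

The class $[\omega_{t+\tau}]-e^{-\tau}[\omega_t]=(1-e^{-\tau})[\omega_\infty]$ is pseudoeffective. So $\log\bv_{t_{k+1}}\ge\log\bv_t-n\sqrt\sigma$ for $t\in[t_k,t_{k+1}]$. Since $\int\rho_k\,d\mu\ge-C$, summation gives
$$\int_0^{t_k}\Big(\log\bv_t-\int\dot u\,d\mu\Big)dt\le(M+n)\sqrt\sigma\,t_k+C .$$
The integrand is the relative entropy $\int\log(d\mu/d\mu_t)\,d\mu$. By Pinsker's inequality it is at least $\frac12\|\mu_t-\mu\|^2$. The lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

Suppose that $\tilde\omega_t$ converges as a current. Then $u_t-\int u_t\,d\mu$ converges in $L^1$. These functions are uniformly quasi-psh, so their gradients converge in $L^1$ too. Thus $\mathbf m_t$ converges in measure, and $\int\phi(\mathbf m_t)\,d\mu$ tends to a constant $c$. By \eqref{Phi} and Lemma \ref{DH},
$$|\Phi(t)-c|\le\|\mu_t-\mu\|+o(1).$$
By Lemma \ref{entropy}, the mean of $|\Phi-c|$ over a period is at most $C_2\sigma^{1/4}$. But $\Phi$ is not constant and does not depend on $\sigma$, so this mean has a positive lower bound independent of $c$ and $\sigma$. For small $\sigma$ this is a contradiction, and part 3) is proved.

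\section{Higher Order Estimates}

It remains to record the regularity statement used above. It is a standard reduction to the real theory; compare \cite{chu}.

\begin{lemm}\label{higher}
Let $u$ be a smooth solution of $\dot u=F(\omega_t+dd^cu)-h$ on a parabolic cylinder in a coordinate chart. Suppose that $|u|\le C$ and that all $\lambda_i$ lie in a compact interval $J$. Then all derivatives of $u$ are bounded away from the parabolic boundary. The bounds depend only on the distance to that boundary, on $C$, $J$ and the background data, and on the restriction of $f$ to a neighborhood of $J$. In particular, if $J\subset(0,\infty)$, they are uniform for small $\epsilon$.
\end{lemm}

\begin{proof}
Change $f$ outside a neighborhood of $J$ to a smooth concave function whose derivative lies between two positive constants. The equation satisfied by $u$ is unaffected. It now reads $\dot u=\tilde F(D^2u,x,t)$, where $\tilde F$ is smooth and concave in the real Hessian.

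The operator $\tilde F$ is uniformly elliptic, because the Hermitian part of a nonnegative real symmetric matrix is nonnegative and has comparable trace. It is Lipschitz in $(x,t)$ with constant $C(1+|D^2u|)$. The parabolic Evans-Krylov estimate for such equations \cite{wang} gives an interior $C^{2+\alpha,1+\alpha/2}$ bound. Differentiating the equation and applying the Schauder estimates gives the remaining bounds.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
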